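\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Ho}{\mathcal H}
\newcommand{\Lo}{\mathcal L}
\newcommand{\ho}{\hat\omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\let\pa\partial
\let\na\nabla
\let\eps\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Global existence for the $\kappa$-LYZ flow]{Global existence for the $\kappa$-LYZ flow and a H\"older estimate for the linearized parabolic complex Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\kappa$-LYZ flow couples the K\"ahler--Ricci flow to the heat flow, run at speed $\kappa$, of a closed $(1,1)$-form. Its stationary points are the K\"ahler metrics of constant scalar curvature. In higher dimension it was known to continue only under a priori bounds on the metric or its curvature and on the form. We prove that for every positive $\kappa\neq1$ the class-preserving flow exists for all time, on every compact K\"ahler manifold and for all initial data. The main step is a H\"older estimate for the heat equation of an evolving K\"ahler metric. It requires bounds on the volume ratio and on the speed of the potential, together with a one-sided condition on its acceleration, but no uniform ellipticity. This is a parabolic counterpart of recent elliptic estimates of Chen--Cheng--Xu and Tian--Zheng.
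\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Presentation of the flow}

On a compact K\"ahler manifold $(X,\ho)$ of complex dimension $n$ we consider the system
\begin{align}
\pa_t\omega&=-\Ric(\omega)+\lambda\omega+\alpha,\label{1.om}\\
\pa_t\alpha&=\kappa\,dd^c\tr_\omega\alpha,\label{1.al}
\end{align}
with initial conditions
\begin{equation}\label{1.IC}
\omega(0)=\ho,\qquad\alpha(0)=\hat\alpha .
\end{equation}
The unknowns are a K\"ahler form $\omega$ and a closed real $(1,1)$-form $\alpha$. The parameters are $\kappa>0$ and $\lambda\in\R$, and $dd^c=i\pa\bar\pa$. Since $\alpha$ is closed, \eqref{1.al} is the Hodge heat equation of the moving metric. At a stationary point $\tr_\omega\alpha$ is constant, so $\omega$ has constant scalar curvature (it is cscK).

Li, Yuan and Zhang \cite{LYZ} introduced the system for $(\kappa,\lambda)=(1,-1)$ as a second order substitute for the Calabi flow. Fei, Guo and Phong \cite{FGP} introduced the parameter $\kappa$. They showed that when $\kappa\ne1$, pointwise bounds on $\omega$, $\omega^{-1}$ and $\alpha$ control all derivatives. Whether these bounds can fail in finite time was left open. Our goal is to show that they cannot.

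\subsection{Description and novelty of the main results}

We use the notation $\omega_\psi=\ho+dd^c\psi$, and we call a smooth $\psi$ a K\"ahler potential if $\omega_\psi>0$. For the flow we make two hypotheses.
\begin{itemize}
\item[\textbf{(H1)}] Manifold: $(X,\ho)$ is a compact connected K\"ahler manifold.
\item[\textbf{(H2)}] Data: $\kappa>0$, $\kappa\ne1$, $\lambda\in\R$, and $\hat\alpha$ is a smooth closed real $(1,1)$-form with $2\pi c_1(X)=\lambda[\ho]+[\hat\alpha]$.
\end{itemize}
The cohomological condition is the normalization of \cite{FGP}. It says that the K\"ahler class does not move. Our first result, Theorem~\ref{thm.flow}, is that under these hypotheses the flow never becomes singular in finite time. No sign, smallness or curvature condition is imposed.

Our second result, Theorem~\ref{thm.holder}, is the linear estimate behind the first. It concerns any smooth family of K\"ahler potentials $(\varphi_t)_{t\in[0,T]}$, with metrics $\omega_t=\omega_{\varphi_t}$, which satisfies the following for some $\Lambda\ge1$.
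\begin{itemize}
\item[\textbf{(H3)}] Volume ratio and speed: $|\log(\omega_t^n/\ho^n)|\le\Lambda$ and $|\dot\varphi_t|\le\Lambda$.
\item[\textbf{(H4)}] Acceleration: $\ddot\varphi_t\le\Delta_{\omega_t}w+\Lambda\tr_{\omega_t}\ho$ for some smooth function $w$ on $X\times[0,T]$ with $|w|\le\Lambda$.
\end{itemize}
We prove that bounded solutions of $\pa_tu=\Delta_{\omega_t}u+O(\tr_{\omega_t}\ho)$ are uniformly H\"older continuous with respect to $\ho$. Static metrics satisfy (H4), and for them the estimate is known \cite{CCX,TZ}. That case cannot be applied by freezing time, because (H3) allows the coefficients to change by order one on arbitrarily short time intervals.

\begin{remark}
We do not treat $\kappa=1$, where the change of unknown \eqref{2.Q} below is not available. We also make no claim about convergence as $t\to\infty$.
\end{remark}

\subsection{Outline of the paper}

Section~\ref{sec.insight} reviews earlier work and explains the estimates. Section~\ref{sec.main} fixes the framework and states the theorems. Section~\ref{sec.static} contains the estimates at a fixed time and Section~\ref{sec.growth} the parabolic ones. The theorems are proved in Sections~\ref{sec.holder} and~\ref{sec.flow}. Auxiliary results are collected in Appendix~\ref{app}.

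\section{Insight from the scalar formulation}\label{sec.insight}

\subsection{Literature review}

Short-time existence and uniqueness for \eqref{1.om}--\eqref{1.IC} follow from standard parabolic theory \cite{LYZ,FGP}. The earlier continuation results in higher dimension are conditional. The flow extends while $\Ric$ and $\alpha$ stay bounded \cite{LYZ,LY}. For $\kappa\ne1$ it extends while $\omega$ stays equivalent to $\ho$ and $\alpha$ stays bounded \cite{FGP}. On Riemann surfaces, \cite{FGP} proves convergence for suitable data. The survey \cite{LL} records the long-time existence conjectures of Li, Yuan and Zhang for the original flow. Fei, Guo and Phong also point out that it was not known how to adapt the cscK estimates of Chen and Cheng \cite{CC} to their parabolic setting.

The formal limit $\kappa\to\infty$ is the pseudo-Calabi flow of Chen and Zheng \cite{CZ}, in which $\alpha$ is harmonic at each time. Its long-time existence was proved recently by Chen, Cheng and Xu \cite{CCX} and by Tian and Zheng \cite{TZ}. Both works establish a H\"older estimate for the \emph{elliptic} linearized complex Monge--Amp\`ere equation under two-sided bounds on the volume ratio. For finite $\kappa$ a parabolic estimate is needed instead. For the real Monge--Amp\`ere operator, the elliptic theory is due to Caffarelli and Guti\'errez \cite{CG} and a parabolic theory to Huang \cite{Hu}.

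We owe a good deal to \cite{TZ}. We use its auxiliary metrics (Lemma~\ref{lem.aux}) and its comparison of balls (Lemma~\ref{lem.nest}). The construction of weights in Section~\ref{sec.static}, by an extremal problem, H\"ormander's estimate and an iteration from fine scales, also follows its strategy. We give a full proof because we need a version involving two metrics. The use of auxiliary Monge--Amp\`ere equations as barriers goes back to \cite{CC,CCp}, and the logarithmic estimate to Moser \cite{Mo}. The new ingredients are in Section~\ref{sec.growth}.

\subsection{Formulation with potentials}

By (H2) there is a smooth $H$ with $\Ric(\ho)-\lambda\ho-\hat\alpha=dd^cH$. The solution of \eqref{1.om}--\eqref{1.IC} is $\omega=\omega_\varphi$, $\alpha=\hat\alpha+dd^cF$, where
\begin{equation}\label{2.pot}
\dot\varphi=\log\frac{\omega^n}{\ho^n}-H+\lambda\varphi+F,\qquad
\dot F=\kappa(\Delta_\omega F+\tr_\omega\hat\alpha),\qquad\varphi(0)=F(0)=0 .
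\end{equation}
Differentiating the first equation gives
\begin{equation}\label{2.acc}
\ddot\varphi=\Delta_\omega(\dot\varphi+\kappa F)+\lambda\dot\varphi+\kappa\tr_\omega\hat\alpha .
\end{equation}
As observed in \cite{FGP}, the system can be diagonalized when $\kappa\ne1$. With $\kappa'=\kappa/(1-\kappa)$,
\begin{equation}\label{2.Q}
Q=\dot\varphi+\kappa'F\qquad\text{solves}\qquad\dot Q=\Delta_\omega Q+\lambda\dot\varphi+\kappa'\tr_\omega\hat\alpha .
\end{equation}

\subsection{Key estimates}

The maximum principle bounds $F$ and $Q$ on finite time intervals. This gives (H3), and then \eqref{2.acc} gives (H4). If $F$ and $Q$ are H\"older continuous, so is the volume ratio, and regularity follows.

The obstacle to the H\"older estimate is the time derivative $\pa_t\omega_t^n=(\Delta_{\omega_t}\dot\varphi_t)\,\omega_t^n$, which has no pointwise bound. It prevents a direct De Giorgi or Moser iteration. We get around it in two ways.

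\smallskip
\noindent{\it Critical density.} A supersolution which is at least $1$ outside a very small set is at least $1/2$ at the centre. We prove this without testing the equation, using a barrier which solves a Monge--Amp\`ere flow.

\smallskip
\noindent{\it Energy of the speed.} To pass from a set of half measure to a very small set, a logarithmic estimate suffices. That estimate tolerates the moving volume form as soon as $\na\dot\varphi_t$ is square integrable. The required bound comes from (H4) and a localized form of the identity
\[
\frac{d}{dt}\int_X\dot\varphi_t\,\omega_t^n+\int_X|\na\dot\varphi_t|^2\,\omega_t^n=\int_X\ddot\varphi_t\,\omega_t^n .
\]

\section{Geometric framework and main results}\label{sec.main}

\subsection{Notation and auxiliary metrics}

For a K\"ahler metric $g$ we write $\Delta_gf=\tr_gdd^cf$ and $|\na f|_g^2=g^{i\bar j}f_if_{\bar j}$. We denote by $|E|$ the $\ho^n$-measure of $E\subset X$. For subsets of $X\times\R$ we use the product with $dt$. Integrals with no measure displayed are taken against $\ho^n$. We set
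\[
\Ho_\Lambda=\{\varphi\text{ K\"ahler potential}:\ |\log(\omega_\varphi^n/\ho^n)|\le\Lambda\}.
\]
In Sections~\ref{sec.static}--\ref{sec.holder}, the constants $c,C$ depend only on $(X,\ho)$, on $\Lambda$, and on the parameters shown as subscripts. The phrase ``for small $r$'' means $r\le r_0$, where $r_0$ may also depend on the other fixed parameters. Nothing depends on the potential or on the base point.

For $n=1$ the operator $\Delta_{\omega_\varphi}$ is uniformly elliptic on $\Ho_\Lambda$, and Theorem~\ref{thm.holder} below follows from the Krylov--Safonov theorem. In its proof we therefore assume $n\ge2$.

\begin{lemma}[see Lemma 2.2 and (2.10a) in \cite{TZ}]\label{lem.aux}
There is $\gamma\in(0,1)$, depending only on $(X,\ho)$ and $\Lambda$, with the following property. For $\varphi\in\Ho_\Lambda$ and $0<r\le1$, let $\varphi^r$ be the K\"ahler potential solving $\omega_{\varphi^r}^n=e^{(\varphi^r-\varphi)/r}\ho^n$, and put $g_r=\omega_{\varphi^r}/r$. Then
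\[
|\varphi^r-\varphi|\le\Lambda r,\qquad c\,r^{-\gamma}\ho\le g_r\le Cr^{-n}\ho,\qquad\Ric(g_r)\ge-Cg_r .
\]
\end{lemma}

We write $d_r$ for the distance of $g_r$, $D_r(x,R)$ for its open balls, and $V_r(x)=|D_r(x,1)|$. The standard consequences of the Ricci bound are listed in Lemma~\ref{lem.ric}.

For each $q\in X$ we fix a coordinate ball $U_q$ centred at $q$, of uniform size, and a smooth function $\hat p$ near $\overline{U_q}$ with $dd^c\hat p=\ho$. Lebesgue measure $dm$ on $U_q$ is uniformly comparable with $\ho^n$. By Lemma~\ref{lem.aux}, for any given $R$ we have $D_r(q,R)\Subset U_q$ for small $r$.

\subsection{Main results}

\begin{theorem}[Global existence]\label{thm.flow}
Assume \emph{(H1)} and \emph{(H2)}. Then the smooth solution of \eqref{1.om}--\eqref{1.IC} exists on $X\times[0,\infty)$.
\end{theorem}

\begin{theorem}[H\"older estimate]\label{thm.holder}
Assume \emph{(H1)}, \emph{(H3)} and \emph{(H4)}. There is $\beta\in(0,1)$, depending only on $(X,\ho)$ and $\Lambda$, such that the following holds. If $u$ is smooth on $X\times[0,T]$ and
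\[
|\pa_tu-\Delta_{\omega_t}u|\le K\tr_{\omega_t}\ho,
\]
then for every $\tau\in(0,T)$,
\[
\|u\|_{C^{\beta,\beta/2}(X\times[\tau,T])}\le C\big(\|u\|_{L^\infty(X\times[0,T])}+K\big).
\]
The norm is taken with respect to $\ho$, and $C$ depends only on $(X,\ho)$, $\Lambda$ and $\tau$.
\end{theorem}

\section{Uniform estimates at a fixed time}\label{sec.static}

\subsection{Extremal weights}

Let $\Phi$ be smooth and strictly plurisubharmonic (psh) near $\overline U$, where $U=U_q$, and let $0<b\le1/4$. Define
\[
Z(\Phi,b)=\min\Big\{\int_U|s|^{2b}e^{-\Phi}dm:\ s\text{ holomorphic on }U,\ |s(q)|^{2b}=e^{\Phi(q)}\Big\}.
\]
The minimum is attained, by the theorems of Montel and Fatou. For a minimizer $s$ we set $\eta=|s|^{2b}e^{-\Phi}$ and $d\mu=\eta\,dm/Z(\Phi,b)$. Thus $\eta(q)=1$ and $\mu$ is a probability measure.

\begin{lemma}\label{lem.poinc}
Every real Lipschitz function $f$ on $U$ satisfies
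$\operatorname{Var}_\mu f\le8\int_U|\na f|^2_{dd^c\Phi}\,d\mu$.
\end{lemma}

\begin{proof}
Let $h\in L^2(\mu)$ be such that $sh$ is holomorphic, and put $h_0=h-h(q)$. For $\tau\in\mathbb C$ the function $s(1+\tau h_0)$ is a competitor, so $\int|1+\tau h_0|^{2b}d\mu\ge1$. We have
\[
|1+z|^{2b}=1+2b\operatorname{Re}z+b^2|z|^2-b(1-b)\operatorname{Re}z^2+o(|z|^2),
\]
and the remainder is at most $C|z|^2$ on all of $\mathbb C$. Let $\tau\to0$ in every direction. Dominated convergence gives
\[
\int h_0\,d\mu=0,\qquad\Big|\int h_0^2\,d\mu\Big|\le\frac b{1-b}\int|h_0|^2d\mu\le\frac13\int|h_0|^2d\mu .
\]
Hence $\|h_0\|^2\le3\|\operatorname{Im}h_0\|^2$ in $L^2(\mu)$.

Now apply H\"ormander's estimate \cite[Chapter VIII]{De} with the weight $\Psi=\Phi+(1-b)\log|s|^2$. It gives $v$ with $\bar\pa v=s\,\bar\pa f$ and
\[
\int_U|v|^2e^{-\Psi}dm\le\int_U|s|^2|\na f|_{dd^c\Phi}^2e^{-\Psi}dm .
\]
Since $|s|^2e^{-\Psi}=\eta$, this reads $\|v/s\|^2\le\int|\na f|^2_{dd^c\Phi}d\mu$. Take $h=f-v/s$, and let $e_0$ be $v/s$ minus its mean. Then $f-\int f\,d\mu=h_0+e_0$, and $\operatorname{Im}h_0=-\operatorname{Im}e_0$ because $f$ is real. Therefore $\|f-\int f\,d\mu\|\le(\sqrt3+1)\|v/s\|$.
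\end{proof}

\begin{proposition}[Localized weights]\label{prop.weight}
There is $N\ge1$, depending only on $(X,\ho)$ and $\Lambda$, with the following property. Let $A\ge0$, $R\ge1$, $\varphi\in\Ho_\Lambda$, $q\in X$, and let $r$ be small. Let $\psi$ be a K\"ahler potential with $|\psi-\varphi|\le Ar$. Write $d=d_r(q,\cdot)$ and $V=V_r(q)$. Then there is a continuous $\eta\ge0$ on $U_q$, smooth where it is positive, with $\eta(q)=1$ and such that:
\begin{itemize}
\item[(i)] for every K\"ahler potential $\psi'$,
\[
dd^c\Big(\log\eta+\frac N{2r}(\varphi^r+\psi-2\psi')\Big)\ge-\frac Nr\,\omega_{\psi'}\quad\text{as currents};
\]
\item[(ii)] $\int_{U_q\cap\{d\ge\tau\}}\eta\le C_Ae^{-\tau}V$ for all $\tau\ge0$, and $\eta\le C_Ae^{-d}$ on $D_r(q,R)$;
\item[(iii)] $\min_{m\in\R}\int_{U_q}|f-m|^2\eta\le C\int_{U_q}|\na f|^2_{g_r+\omega_\psi/r}\,\eta$ for real Lipschitz $f$.
\end{itemize}
\end{proposition}

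\begin{proof}
Let $p=(\hat p+\varphi^r)/r$, so that $dd^cp=g_r$. For $k\ge1$ put $v_k=|D_r(q,k^{-1/2})|$.

\smallskip
\noindent{\it Step 1. Concentration.} Suppose that $dd^c\Phi\ge\frac k2g_r$ and $|\Phi-kp|\le B$, and write $Z=Z(\Phi,b)$. Let $\ell$ be a median of $\sqrt k\,d$ under $\mu$. Lemma~\ref{lem.poinc} implies exponential concentration \cite{GM}: for an absolute constant $a>0$,
\begin{equation}\label{4.conc}
\mu\big(|\sqrt k\,d-\ell|\ge\tau\big)\le Ce^{-a\tau}.
\end{equation}
The function $\tilde\eta=|s|^{2b}e^{-kp}$ satisfies $\Delta_{g_r}\tilde\eta\ge-kn\tilde\eta$. By Lemma~\ref{lem.ric}(b),
\begin{equation}\label{4.mv}
\eta(y)\le C_B\,Z\,\frac{\mu(D_r(y,k^{-1/2}))}{|D_r(y,k^{-1/2})|}\qquad\text{if }D_r(y,1)\subset U_q .
\end{equation}
Taking $y=q$ and using \eqref{4.conc}, we obtain
\begin{equation}\label{4.ell}
e^{a\ell}\le C_B\,Z/v_k .
\end{equation}

\smallskip
\noindent{\it Step 2. Iteration from a fine scale.} Let $C_0$ be the constant in Lemma~\ref{lem.ric}(a). Choose $N$ with $C_0/\sqrt N\le a/8$ and $a\sqrt N\ge C_0+2$. Fix an integer $J$. For $k=N,2N,\dots,2^JN$, put
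\[
b_k=\frac{k}{2^{J+2}N},\qquad Z_k=Z(kp,b_k),\qquad x_k=\log(Z_k/v_k),
\]
and let $\eta_k,\mu_k,\ell_k$ be the associated objects. For $k\ge 2N$, a minimizer for $Z_k$ is a competitor for $Z_{k/2}$, with integrand $\eta_k^{1/2}$.

Consider the shells $S_j=U_q\cap\{j\le\sqrt k\,d<j+1\}$. By Lemma~\ref{lem.ric}(a) and the choice of $N$, we have $|S_j|^{1/2}\le Ce^{aj/4}v_k^{1/2}$. The Cauchy--Schwarz inequality and \eqref{4.conc} then give
\[
Z_{k/2}\le C\sum_j\big(|S_j|\,Z_k\,\mu_k(S_j)\big)^{1/2}
\le C(Z_kv_k)^{1/2}\sum_je^{aj/4-a|j-\ell_k|/2}\le C(Z_kv_k)^{1/2}e^{a\ell_k/4}.
\]
By \eqref{4.ell} and $v_{k/2}\ge v_k$, it follows that
\[
x_{k/2}\le\tfrac34x_k+C .
\]
For $k=2^JN$ we have $b_k=1/4$. The Ohsawa--Takegoshi theorem \cite{OT} gives a holomorphic $s$ with $|s(q)|^2=e^{4kp(q)}$ and $\int|s|^2e^{-4kp}dm\le C$. By H\"older's inequality $Z_k\le C$, and so $x_k\le C+n\log k-\log V$. This bound grows only linearly in $J$. Taking $J$ large we conclude that $Z(Np,b_N)\le CV$.

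\smallskip
\noindent{\it Step 3. Conclusion.} Take $b=b_N$ and $\Phi=\frac N2\big(p+(\hat p+\psi)/r\big)$. Then $dd^c\Phi=\frac N2(g_r+\omega_\psi/r)$ and $|\Phi-Np|\le C_A$. Hence $Z(\Phi,b)\le C_AV$, and \eqref{4.ell} gives $\ell\le C_A$. Property (i) holds because $\log\eta+\Phi$ is psh, and (iii) is Lemma~\ref{lem.poinc}. By \eqref{4.conc},
\[
\mu(d\ge\tau)\le C_Ae^{-(C_0+2)\tau},
\]
which gives the first part of (ii). The second part follows from \eqref{4.mv}, since Lemma~\ref{lem.ric}(a) gives $V\le C(1+d(y))^{2n}e^{C_0d(y)}|D_r(y,N^{-1/2})|$.
\end{proof}

\subsection{Three consequences}

In this subsection $\varphi\in\Ho_\Lambda$ and $r$ is small.

\begin{corollary}[Barrier]\label{cor.bar}
Let $0\le R<R'$. There is a smooth function $G$ on $D_r(q,R')$ with
\[
dd^cG\le\frac Nr\,\omega_\varphi,\qquad G\ge d_r(q,\cdot)-R-C,\qquad G\le C\ \text{ on }\{d_r(q,\cdot)\le R\},
\]
where $C$ does not depend on $R$ or $R'$.
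\end{corollary}

\begin{proof}
For $y$ with $d_r(q,y)\le R$, let $\eta_y$ be the weight centred at $y$, with $\psi=\varphi$ and radius $2R'+1$. Put $l_y=\log\eta_y+\frac N{2r}(\varphi^r-\varphi)$. On $D_r(q,R')$ we have $dd^cl_y\ge-N\omega_\varphi/r$ and $l_y\le C+R-d_r(q,\cdot)$, and also $l_y(y)\ge-C$. By compactness, finitely many of the $l_y$ have maximum at least $-C-1$ on $\{d_r(q,\cdot)\le R\}$. Let $-G$ be a regularized maximum \cite[Chapter I]{De} of these functions and the constant $-R'$. It is smooth, because each $l_y$ is inactive near its poles.
\end{proof}

\begin{corollary}[Poincar\'e inequality with a small error]\label{cor.poinc}
For $R\ge1$ and $\eps>0$ there are $R'\ge R+1$ and $C'$ such that the following holds. If $\psi$ is a K\"ahler potential with $|\psi-\varphi|\le\Lambda r$ and $f:D_r(q,R')\to[0,1]$ is smooth, then
\[
\min_{m\in\R}\int_{D_r(q,R)}|f-m|^2\le\eps V_r(q)+C'r\int_{D_r(q,R')}|\na f|^2_{\omega_\psi}.
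\]
\end{corollary}

\begin{proof}
Let $\eta$ be the weight of Proposition~\ref{prop.weight} with radius $\max(2R,R')$, and let $V=V_r(q)$. By (i) with $\psi'=\varphi^r$, and by (ii), the function $-\log\eta$ differs by a bounded function from some $w\ge0$ on $D_r(q,2R)$ with $\Delta_{g_r}w\le C$ and $w(q)\le C$. Lemma~\ref{lem.ric}(c) gives
\[
|D_r(q,R)\cap\{\eta<e^{-\tau}\}|\le C_RV/\tau\qquad(\tau\ge1).
\]
Apply (iii) to $f\chi$, where $\chi=\min(1,(R'-d)_+)$. The minimizing constant $m$ lies in $[0,1]$. The norm in (iii) is dominated both by $r|\na\cdot|^2_{\omega_\psi}$ and by $|\na\cdot|^2_{g_r}$. We use the first for $f$ and the second for $\chi$. With (ii), this gives
\[
\int_{D_r(q,R)}|f-m|^2\le\frac{C_RV}\tau+Ce^\tau\Big(e^{-R'}V+r\int_{D_r(q,R')}|\na f|^2_{\omega_\psi}\Big).
\]
Choose first $\tau$ and then $R'$ large.
\end{proof}

\begin{corollary}[Local stability]\label{cor.stab}
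Let $M\ge1$ and $\phi\in\Ho_{\Lambda+M}$, with $0\le\varphi-\phi\le Mr$ on $X$. If $(\varphi-\phi)(x)\ge r$ at some point $x$, then $\int_X(\varphi-\phi)\ge c_M\,rV_r(x)$.
\end{corollary}

\begin{proof}
Let $\Lambda'=\Lambda+M$ and $s=\theta r$, with $\theta\in(0,1)$ to be chosen. Let $g'=\omega_{\phi^s}/s$ be the auxiliary metric of $\phi$ at scale $s$, and let $V'$ be the measure of its unit ball at $x$. The function
\[
w=\big((\varphi-\phi^s)/r-\Lambda'\theta\big)_+
\]
satisfies $w\le(\varphi-\phi)/r$, $\Delta_{g'}w\ge-n\theta$ and $w(x)\ge1-2\Lambda'\theta$. Lemma~\ref{lem.ric}(b), applied to $w+n\theta$, gives
\[
1-2\Lambda'\theta\le C_M\Big(\frac1{V'}\int_Xw+\theta\Big).
\]
Fix $\theta=\theta(M)$ small. Then $\int_X(\varphi-\phi)\ge c_MrV'$.

It remains to compare the volumes. Let $\eta'$ be the weight of Proposition~\ref{prop.weight} for the potential $\phi$, the scale $s$, the centre $x$ and $\psi=\phi$. Then $\int\eta'\le C_MV'$. Use (i) with $\psi'=\varphi^r$, noting that $|\varphi^r-\phi|\le C_Ms$. It shows that $\eta'$ is comparable, within a factor $C_M$, to a function $\tilde\eta$ with $\Delta_{g_r}\tilde\eta\ge-C_M\tilde\eta$. Lemma~\ref{lem.ric}(b) for $g_r$ gives $1=\eta'(x)\le C_MV'/V_r(x)$.
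\end{proof}

\section{The growth lemma}\label{sec.growth}

In this section we assume (H3) and (H4). We fix $q\in X$, $t_0\in(0,T]$ and a small $r\le t_0$. All balls are those of the frozen potential $\varphi=\varphi_{t_0}$, and we abbreviate
\[
I=[t_0-r,t_0],\qquad D(R)=D_r(q,R),\qquad V=V_r(q),\qquad d=d_r(q,\cdot).
\]
The operators $\Delta$ and $\na$ are those of $\omega_t$ at the current time, and $\Lo=\pa_t-\Delta$. On $I$ we have $|\varphi_t-\varphi|\le\Lambda r$.

If $G$ is given by Corollary~\ref{cor.bar}, then $G_t=G+N(\varphi_t-\varphi)/r$ satisfies
\begin{equation}\label{5.G}
\Delta G_t\le\frac{C}r,\qquad|\pa_tG_t|\le\frac{C}r,\qquad G_t\ge d-R-C_*,\qquad G_t\le C_*\ \text{ on }\{d\le R\}.
\end{equation}
Here $C$ and $C_*$ do not depend on $R$ or $R'$.

\subsection{Energy of the speed}

\begin{lemma}\label{lem.cut}
For each $R\ge1$ there is a smooth $\zeta:X\times I\to[0,1]$, equal to $1$ on $D(R)\times I$ and supported in $D(R+C)\times I$, such that
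\begin{equation}\label{5.cut}
\int_X\big(|\na\zeta|^2+|\Delta\zeta^2|+|\pa_t\zeta|\big)\,\omega_t^n\le\frac{C_RV}r\qquad(t\in I).
\end{equation}
Moreover,
\begin{equation}\label{5.speed}
\int_I\int_{D(R)}|\na\dot\varphi_t|^2\,\omega_t^n\,dt\le C_RV .
\end{equation}
\end{lemma}

\begin{proof}
Take $R'=R+2C_*+3$ in \eqref{5.G}. Let $\Xi$ be smooth, convex and nonincreasing, with $\Xi=0$ on $[C_*+2,\infty)$ and $\Xi''\ge1$ on $(-\infty,C_*+1]$. Then $\Xi(G_t)$ has compact support in $D(R')$, and $\Delta\Xi(G_t)\ge\Xi''(G_t)|\na G_t|^2-C_R/r$. Integrating, we get
\[
\int_{\{G_t\le C_*+1\}}|\na G_t|^2\,\omega_t^n\le C_RV/r .
\]
Let $\zeta=\chi(G_t)$, where $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,C_*]$ and to $0$ on $[C_*+1,\infty)$. The bounds on $\na\zeta$ and $\pa_t\zeta$ follow. On the support of $\zeta$ we have $\Delta\zeta^2\ge-C(1/r+|\na G_t|^2)$, and $\Delta\zeta^2$ has integral zero. This proves \eqref{5.cut}.

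By Lemma~\ref{lem.aux}, $\tr_{\omega_t}\ho\le Cr^{-1}\tr_{\omega_t}\omega_{\varphi^r}=Cr^{-1}\big(n+\Delta(\varphi^r-\varphi_t)\big)$. Since $|\varphi^r-\varphi_t|\le2\Lambda r$, integration by parts and \eqref{5.cut} give $\int\zeta^2\tr_{\omega_t}\ho\;\omega_t^n\le C_RV/r$. By (H4), therefore,
\[
\int_X\zeta^2\ddot\varphi_t\,\omega_t^n\le\int_Xw\,\Delta\zeta^2\,\omega_t^n+\frac{C_RV}r\le\frac{C_RV}r .
\]
Using $\pa_t\omega_t^n=(\Delta\dot\varphi_t)\omega_t^n$, we obtain
\begin{align*}
\frac d{dt}\int_X\zeta^2\dot\varphi_t\,\omega_t^n
&=\int_X\big(\zeta^2\ddot\varphi_t+\dot\varphi_t\pa_t\zeta^2-\zeta^2|\na\dot\varphi_t|^2-2\zeta\dot\varphi_t\langle\na\zeta,\na\dot\varphi_t\rangle\big)\omega_t^n\\
&\le\frac{C_RV}r-\frac12\int_X\zeta^2|\na\dot\varphi_t|^2\,\omega_t^n .
\end{align*}
Integrating over $I$ proves \eqref{5.speed}.
\end{proof}

\subsection{Critical density}

\begin{proposition}\label{prop.crit}
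There is $R_1\ge1$, depending only on $(X,\ho)$ and $\Lambda$, such that for every $\sigma\in(0,1]$ there is $\eps_1>0$ with the following property. Let $J=[t_1-\sigma r,t_1]\subset I$, and let $u\ge0$ be smooth with $\Lo u\ge0$ on $D(R_1+1)\times J$. If the subset $A=\{u<1\}$ of this cylinder has $|A|\le\eps_1rV$, then $u(q,t_1)\ge1/2$.
\end{proposition}

\begin{proof}
The constants $R_1$ and $M\ge1$ will be fixed in Step 3. In Steps 1 and 2, $\eps_1$ is taken small in terms of them.

\smallskip
\noindent{\it Step 1. An auxiliary flow.} Choose a smooth $f:X\times J\to[0,M]$, supported in $A$ and equal to $M$ on $\{u\le3/4\}\cap(\overline{D(R_1)}\times J)$. Let $\psi$ be the smooth solution on $X\times J$ of
\[
\dot\psi=\log\rho-f,\qquad\rho=\omega_\psi^n/\omega_\varphi^n,\qquad\psi(t_1-\sigma r)=\varphi ;
\]
see \cite{Cao,To}. By the maximum principle, $\psi\le\varphi$.

Let $\mathcal E$ be the Aubin--Mabuchi energy. It is concave, and its differential at $\psi$ is $\omega_\psi^n$. Put $\mathsf h(\rho)=\rho\log\rho-\rho+1\ge0$, and recall that $\int(\rho-1)\omega_\varphi^n=0$. Then
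\[
\int_X(\varphi-\psi(t_1))\,\omega_\varphi^n\le\mathcal E(\varphi)-\mathcal E(\psi(t_1))=\int_J\int_X\big(f\rho-\mathsf h(\rho)\big)\,\omega_\varphi^n\,dt .
\]
Since $f\rho\le\frac12\mathsf h(\rho)+\frac12(e^{2f}-1)$, we get
\[
\int_X(\varphi-\psi(t_1))\,\omega_\varphi^n+\frac12\int_J\int_X\mathsf h(\rho)\,\omega_\varphi^n\,dt\le C_M|A| .
\]
Moreover $\dot\psi\le\log\rho\le1+\mathsf h(\rho)$. So, at every point of $X$,
\[
\max_{t\in J}(\varphi-\psi(t))\le\varphi-\psi(t_1)+r+\int_J\mathsf h(\rho)\,dt .
\]
Hence the compact set $E=\{x:\max_J(\varphi-\psi)(x,\cdot)\ge2r\}$ satisfies $|E|\le C_M\eps_1V$.

\smallskip
\noindent{\it Step 2. The bound $\varphi-\psi\le5r$.} Choose a smooth $f':X\to[0,M]$, equal to $M$ on $E\cap\overline{D(R_1+1)}$, whose support lies in $D(R_1+2)$ and has measure at most $|E|+\eps_1V$. By the Aubin--Yau theorem \cite{Yau} there is a K\"ahler potential $\phi$ with
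\[
\omega_\phi^n=e^{f'-v}\omega_\varphi^n,\qquad v=(\varphi-\phi)/r .
\]
The maximum principle gives $0\le v\le M$, so $\phi\in\Ho_{\Lambda+M}$. Integrating the equation gives
\[
\int_X(1-e^{-v})\,\omega_\varphi^n=\int_Xe^{-v}(e^{f'}-1)\,\omega_\varphi^n,
\]
and therefore $\int_Xv\le C_M\eps_1V$.

Suppose that $v$ has a maximum larger than $1$, at a point $x$. Then $f'(x)\ge v(x)>0$, so $x\in D(R_1+2)$ and $V_r(x)\ge c_{R_1}V$. This contradicts Corollary~\ref{cor.stab} when $\eps_1$ is small. Thus $v\le1$.

Now suppose that $\phi-\psi-2(t-t_1+\sigma r)$ has a maximum at least $2r$ on $X\times J$, attained at $(x,t)$. Since $\phi\le\varphi$, we have $t>t_1-\sigma r$ and $x\in E$. At this point $\dot\psi\le-2$ and $\omega_\psi\ge\omega_\phi$. We also have $f'(x)\ge f(x,t)$, because either $f'(x)=M$ or $f(x,t)=0$. Hence
\[
\dot\psi\ge f'-v-f\ge-1,
\]
a contradiction. So $\phi-\psi\le4r$, and $\varphi-\psi\le5r$.

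\smallskip
\noindent{\it Step 3. Comparison.} Since $\log\rho\le\tr_{\omega_t}\omega_\psi+2\Lambda$, we have
\[
\Lo(\varphi_t-\psi)=\dot\varphi_t-n+\tr_{\omega_t}\omega_\psi-\log\rho+f\ge f-C .
\]
Let $G_t$ be as in \eqref{5.G} with $R=0$ and $R'=R_1+1$. The function $B=G_t+(\varphi_t-\psi)/r$ satisfies
\[
B\ge d-C_1,\qquad B(q,t_1)\le C_1,\qquad r\Lo B\ge f-C_1,
\]
where $C_1\ge1$ does not depend on $R_1$, $M$ or $\sigma$. Fix $R_1=8C_1$ and $M=C_1+2R_1/\sigma$, and set
\[
W=u+\frac B{R_1}+\frac{t_1-t}{\sigma r}\qquad\text{on }\overline{D(R_1)}\times J .
\]
On the parabolic boundary $W\ge7/8$. Where $u\ge3/4$ we have $W\ge5/8$. Where $u<3/4$ we have $f=M$, so $r\Lo W\ge1/\sigma>0$. By the minimum principle, $W\ge5/8$ everywhere. Evaluating at $(q,t_1)$ gives $u(q,t_1)\ge1/2$.
\end{proof}

\subsection{From half measure to a pointwise bound}

Let $R_0$ be the radius given by Lemma~\ref{lem.nest}.

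\begin{proposition}[Growth lemma]\label{prop.growth}
There are $\sigma\in(0,1/3]$, $R_*\ge R_0+1$ and $c_*>0$, depending only on $(X,\ho)$ and $\Lambda$, with the following property. Let $u\ge0$ be smooth with $\Lo u\ge0$ on $D(R_*)\times I$. Suppose that $u\ge1$ on at least half of $D(1)\times[t_0-3\sigma r,t_0-2\sigma r]$. Then
\[
u\ge c_*\qquad\text{on }D(R_0)\times[t_0-\sigma r,t_0].
\]
\end{proposition}

\begin{proof}
Let $\zeta_1$ be the cutoff of Lemma~\ref{lem.cut} for $R=1$. Fix $R_2\ge R_0+R_1+1$ such that $D(R_2)$ contains its support at all times. We shall choose $\sigma$, then $\eps$, then $R_3$ and $R_*$, and finally a large $L$. Put
\[
f=\frac1L\log\frac{1+u}{e^{-L}+u}\in[0,1].
\]
The function $(e^{-L}+u)/(1+u)$ is concave and increasing in $u$, so it is a supersolution. Hence $\Lo f\le-L|\na f|^2$. For a smooth $z$ and a cutoff $\zeta$ we have
\begin{equation}\label{5.id}
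\frac d{dt}\int_Xz\zeta^2\,\omega_t^n=\int_X\Big(\zeta^2\Lo z+\zeta^2\Delta z+z\,\pa_t\zeta^2-\langle\na(z\zeta^2),\na\dot\varphi_t\rangle\Big)\omega_t^n .
\end{equation}

\smallskip
\noindent{\it Step 1. The function $f$ is nearly constant in space.} Let $R_3$ be the radius $R'$ of Corollary~\ref{cor.poinc} for $R=R_2$ and error $\eps/512$. Let $\zeta$ be the cutoff for $R=R_3$, and let $D(R_*)$ contain its support. Take $z=f$ in \eqref{5.id}, move the Laplacian in the second term onto $\zeta^2$, and integrate over $I$. Using $0\le f\le1$, Lemma~\ref{lem.cut} and Young's inequality, we get
\begin{equation}\label{5.log}
(L-1)\int_I\int_{D(R_3)}|\na f|^2\,\omega_t^n\,dt\le C_{R_3}V .
\end{equation}
Call $t\in I$ \emph{good} if there is a number $m(t)$ with
\[
\big|\{x\in D(R_2):|f(x,t)-m(t)|>1/16\}\big|\le\eps V .
\]
Apply Corollary~\ref{cor.poinc} with $\psi=\varphi_t$, together with \eqref{5.log} and Chebyshev's inequality. For $L$ large, the times that are not good have measure at most $\eps\sigma r$.

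\smallskip
\noindent{\it Step 2. The constant stays below $1/2$.} Consider the times in $[t_0-3\sigma r,t_0-2\sigma r]$ at which $|\{u\ge1\}\cap D(1)|\ge V/4$. By hypothesis they have measure at least $\sigma r/3$. If $\eps<1/4$, one of them, say $t'$, is good. Where $u\ge1$ we have $f\le(\log2)/L\le1/16$. Hence $m(t')\le1/8$.

Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $[0,1/4]$ and to $1$ on $[3/8,1]$. Put
\[
Y(t)=\int_X\Theta(f)\zeta_1^2\,\omega_t^n .
\]
Then $Y(t')\le C\eps V$. Use \eqref{5.id} with $z=\Theta(f)$ and $\zeta=\zeta_1$, and note that $\Lo z\le C|\na f|^2$. After integrating the second term by parts, we get
\[
Y'\le C\int_{D(R_2)}\Big(|\na f|^2+|\na f||\na\zeta_1|+|\na f||\na\dot\varphi_t|+|\pa_t\zeta_1|+|\na\zeta_1||\na\dot\varphi_t|\Big)\omega_t^n .
\]
Integrate over $[t',t]$ with $t\le t_0$, an interval of length at most $3\sigma r$. By \eqref{5.log} and Lemma~\ref{lem.cut}, the first three terms contribute at most $C_{R_3}V/\sqrt L$. The last two contribute at most $C\sqrt\sigma\,V$. Thus
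\[
Y(t)\le\big(C\eps+C\sqrt\sigma+C_{R_3}L^{-1/2}\big)V\qquad(t'\le t\le t_0).
\]
On the other hand, at a good time with $m(t)\ge1/2$ we would have $Y(t)\ge e^{-\Lambda}(1-\eps)V$. Fix $\sigma$ small. Then, for $\eps$ small and $L$ large, $m(t)<1/2$ at every good $t\in[t',t_0]$.

\smallskip
\noindent{\it Step 3. Conclusion.} It follows that $f\le9/16$ on $D(R_2)\times[t_0-2\sigma r,t_0]$, outside a set of measure at most $C\eps rV$. Where $f\le9/16$ we have $u\ge e^{-9L/16}-e^{-L}\ge e^{-L}$.

Let $y\in D(R_0)$ and $t_1\in[t_0-\sigma r,t_0]$. Then $V_r(y)\ge cV$ and $D_r(y,R_1+1)\subset D(R_2)$. If $\eps$ is small in terms of $\eps_1(\sigma)$, Proposition~\ref{prop.crit} applies to $e^Lu$ with centre $y$. It gives $u(y,t_1)\ge e^{-L}/2$.
\end{proof}

\section{Proof of the H\"older estimate}\label{sec.holder}

\begin{proof}[Proof of Theorem~\ref{thm.holder}]
Fix $(q,t_0)\in X\times[\tau,T]$ and keep the notation of Section~\ref{sec.growth}. For small $r\le\tau$ put
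\[
\mathcal Q_r=D_r(q,R_*)\times[t_0-r,t_0],\qquad o(r)=\osc_{\mathcal Q_r}u .
\]
We first remove the source term. By Lemma~\ref{lem.aux},
\[
\Lo(\varphi_t-\varphi^r)=\dot\varphi_t-n+\tr_{\omega_t}\omega_{\varphi^r}\ge c\,r^{1-\gamma}\tr_{\omega_t}\ho-\Lambda-n .
\]
Therefore
\[
b=c^{-1}Kr^{\gamma-1}\big(\varphi_t-\varphi^r+2\Lambda r+(\Lambda+n)(t-t_0+r)\big)
\]
satisfies $\Lo b\ge K\tr_{\omega_t}\ho$ and $0\le b\le CKr^\gamma$ on $X\times I$.

The two functions $u-\inf_{\mathcal Q_r}u+b$ and $\sup_{\mathcal Q_r}u-u+b$ are nonnegative supersolutions on $\mathcal Q_r$. One of them is at least $o(r)/2$ on half of $D(1)\times[t_0-3\sigma r,t_0-2\sigma r]$. Proposition~\ref{prop.growth} gives
\[
\osc_{D_r(q,R_0)\times[t_0-\sigma r,t_0]}u\le(1-c_*/2)\,o(r)+CKr^\gamma .
\]
By Lemma~\ref{lem.nest}, there is $\theta\le\sigma$, depending only on $(X,\ho)$ and $\Lambda$, with $D_{\theta r}(q,R_*)\subset D_r(q,R_0)$. Hence
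\[
o(\theta r)\le(1-c_*/2)\,o(r)+CKr^\gamma .
\]
Iterate from $r_1=\min(r_0,\tau)$. For some $\beta'>0$, depending only on $(X,\ho)$ and $\Lambda$, we obtain
\[
o(r)\le C_\tau(\|u\|_\infty+K)\,r^{\beta'}\qquad\text{for }r=\theta^jr_1,\ j\ge0 .
\]
Finally, by Lemma~\ref{lem.aux}, $D_r(q,R_*)$ contains the $\ho$-ball of radius $cr^{n/2}$ about $q$. As $(q,t_0)$ is arbitrary, the theorem follows.
\end{proof}

\section{Global existence for the flow}\label{sec.flow}

\begin{proof}[Proof of Theorem~\ref{thm.flow}]
Suppose that the maximal existence time $T$ is finite. In this section the constants depend on the data and on $T$. We write $S=\tr_\omega\ho$.

\smallskip
\noindent{\it Step 1. Bounds of order zero.} Let $y(t)=\max_X|\dot\varphi(\cdot,t)|$, and let $(u,k)$ be either $(F,\kappa)$ or $(Q,1)$. By \eqref{2.pot} and \eqref{2.Q},
\[
|(\pa_t-k\Delta_\omega)u|\le C_2S+|\lambda|\,y,\qquad(\pa_t-k\Delta_\omega)\varphi=\dot\varphi-kn+kS .
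\]
With $A=C_2/k$ we therefore have
\[
(\pa_t-k\Delta_\omega)(\pm u-A\varphi)\le C(1+y).
\]
Since $|\varphi|\le\int_0^ty$, the maximum principle gives $\max_X|u(\cdot,t)|\le C+C\int_0^ty$. But $\dot\varphi=Q-\kappa'F$, so
\[
y(t)\le C+C\int_0^ty .
\]
By Gronwall's lemma, $\dot\varphi$, $\varphi$, $F$ and $Q$ are bounded on $X\times[0,T)$. By \eqref{2.pot}, so is $\log(\omega^n/\ho^n)$.

\smallskip
\noindent{\it Step 2. H\"older continuity of the volume ratio.} Step 1 gives (H3). By the arithmetic--geometric mean inequality it also gives $S\ge c>0$. Hence \eqref{2.acc} gives (H4), with $w=\dot\varphi+\kappa F$. Both hypotheses survive the change of time $t\mapsto\kappa t$, with a different $\Lambda$. Furthermore,
\[
|(\pa_t-\Delta_\omega)Q|+|(\pa_t-\Delta_\omega)\varphi|+|(\pa_t-\kappa\Delta_\omega)F|\le CS .
\]
Apply Theorem~\ref{thm.holder} on $[0,T']$ for all $T'<T$. It shows that $Q$, $\varphi$ and $F$ are uniformly H\"older continuous on $X\times[T/2,T)$. The same then holds for
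\[
\log(\omega^n/\ho^n)=Q-(1+\kappa')F+H-\lambda\varphi .
\]

\smallskip
\noindent{\it Step 3. Continuation.} By Lemma~\ref{lem.lwz}, the functions $\varphi(\cdot,t)$, $t\in[T/2,T)$, are bounded in $C^{2,\beta'}(X)$ for some $\beta'>0$. Together with the lower bound on the volume ratio, this makes $\omega$ uniformly equivalent to $\ho$. Interpolation with $|\dot\varphi|\le C$ gives
\[
\|\varphi(t)-\varphi(s)\|_{C^2}\le C|t-s|^{\beta'/(2+\beta')} .
\]
The equation for $F$ is thus uniformly parabolic, with H\"older continuous coefficients and source. By the Schauder estimates, $dd^cF$ is bounded, and hence so is $\alpha$.

Lemma~\ref{lem.fgp} now bounds all derivatives of $\omega$ and $\alpha$ on $[0,T)$. The solution converges smoothly as $t\to T$, and the limit of $\omega$ is a K\"ahler form. Short-time existence extends the solution past $T$, which is a contradiction.
\end{proof}

\appendix
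\section{Auxiliary results}\label{app}

The volume form of $g_r$ is comparable to a constant multiple of $\ho^n$, and $\Ric(g_r)\ge-Cg_r$. The following facts are therefore standard. They are the Bishop--Gromov inequality, the mean value inequality, the weak Harnack inequality and the heat kernel lower bound.

\begin{lemma}[see \cite{LiYau,SC}]\label{lem.ric}
Let $\varphi\in\Ho_\Lambda$ and $0<r\le1$. Differential inequalities are understood in the weak sense.
\begin{itemize}
\item[(a)] If $0<\rho\le R$, then $|D_r(x,R)|\le C(R/\rho)^{2n}e^{C_0R}|D_r(x,\rho)|$.
\item[(b)] If $\rho\le1$ and $w\ge0$ is continuous with $\Delta_{g_r}w\ge-a\rho^{-2}w$ on $D_r(x,\rho)$, then $w(x)\le C_a|D_r(x,\rho)|^{-1}\int_{D_r(x,\rho)}w$.
\item[(c)] If $R\ge1$ and $w:D_r(x,2R)\to[0,\infty]$ is continuous with $\Delta_{g_r}w\le a$, where $a\ge0$, then $\int_{D_r(x,R)}w\le C_RV_r(x)(w(x)+a)$.
\item[(d)] Let $P_r=e^{\Delta_{g_r}}$, viewed as a Markov kernel. There is a probability measure $m_x$ such that $P_r(y,\cdot)\ge c_R\,m_x$ for all $y\in D_r(x,R)$.
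\end{itemize}
\end{lemma}

The next statement is Lemma 5.1 in \cite{TZ}. We include a short proof, based like theirs on composing heat kernels at dyadic scales.

\begin{lemma}\label{lem.nest}
There is $R_0\ge1$, depending only on $(X,\ho)$ and $\Lambda$, with the following property. For each $R$ there is $J_R$ such that $D_{2^{-J}r}(x,R)\subset D_r(x,R_0)$ for all $J\ge J_R$, all $\varphi\in\Ho_\Lambda$, all $x\in X$ and all small $r$.
\end{lemma}

\begin{proof}
Given $K\ge1$ and a small $r$, let $G$ be the barrier of Corollary~\ref{cor.bar} centred at $x$, with radii $0$ and $K+1$. Extend $u=\min(G+C,K)$ to $X$ by the value $K$. Then
\[
u\ge\min(d_r(x,\cdot),K),\qquad u(x)\le C,\qquad dd^cu\le N\omega_\varphi/r .
\]
For $s\le r$ we have $\Delta_{g_s}\big(u+N(\varphi^s-\varphi)/r\big)\le Nns/r$, and so $P_su\le u+Cs/r$.

Put $s_j=2^js$, and define probability measures by $\nu_j^x(f)=(P_{s_0}\cdots P_{s_{j-1}}f)(x)$. Summing the errors, we obtain
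\begin{equation}\label{A.tail}
\nu_j^x\big(X\setminus D_r(x,K)\big)\le C/K\qquad\text{whenever }s_{j-1}\le r .
\end{equation}
Let $y\in D_s(x,R)$. By Lemma~\ref{lem.ric}(d), both $\nu_1^x$ and $\nu_1^y$ dominate $c_Rm_x$. Choose $K$ with $C/K<c_R/2$. Then \eqref{A.tail} shows that $D_r(x,K)$ and $D_r(y,K)$ meet. Thus $d_r(x,y)\le K_R$ for all small $r\ge s$.

Now fix $K_0\ge1$ with $C/K_0\le1/8$, and let $\delta_j$ be the mass of $(\nu_j^x-\nu_j^y)_+$. By \eqref{A.tail}, each of $\nu_j^x$ and $\nu_j^y$ has mass at most $1/8$ outside $D_{s_j}(x,K_R+K_0)$. So the positive and negative parts of $\nu_j^x-\nu_j^y$ each have mass at least $\delta_j-1/8$ in this ball. Lemma~\ref{lem.ric}(d) gives
\[
\delta_{j+1}\le\delta_j-c_R'(\delta_j-1/8)_+ .
\]
Hence $\delta_J\le1/2$ for $J\ge J_R$. With $r=s_J$, the measure $\nu_J^x$ gives mass at least $7/8$ to $D_r(x,K_0)$ and at least $3/8$ to $D_r(y,K_0)$. These balls therefore meet, and we may take $R_0=2K_0$.
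\end{proof}

\begin{lemma}[see \cite{LWZ}]\label{lem.lwz}
Let $\beta\in(0,1)$ and $B>0$. There are $\beta'>0$ and $C$, depending only on $(X,\ho)$, $\beta$ and $B$, such that every K\"ahler potential $\psi$ with $\|\log(\omega_\psi^n/\ho^n)\|_{C^\beta}\le B$ satisfies $\|\psi-\sup_X\psi\|_{C^{2,\beta'}}\le C$.
\end{lemma}

\begin{lemma}[see Theorem 1 in \cite{FGP}]\label{lem.fgp}
Assume \emph{(H1)} and \emph{(H2)}. Let $(\omega,\alpha)$ solve \eqref{1.om}--\eqref{1.IC} on $[0,T)$, and suppose that $K^{-1}\ho\le\omega\le K\ho$ and $-K\omega\le\alpha\le K\omega$ for some constant $K$. Then all spatial derivatives of $\omega$ and $\alpha$ are bounded on $X\times[0,T)$.
\end{lemma}

\begin{thebibliography}{99}

\bibitem{CG} L. Caffarelli and C. Guti\'errez. Properties of the solutions of the linearized Monge--Amp\`ere equation. {\em Amer. J. Math.}, 119:423--465, 1997.

\bibitem{Cao} H.-D. Cao. Deformation of K\"ahler metrics to K\"ahler--Einstein metrics on compact K\"ahler manifolds. {\em Invent. Math.}, 81:359--372, 1985.

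\bibitem{CC} X. Chen and J. Cheng. On the constant scalar curvature K\"ahler metrics (I): a priori estimates. {\em J. Amer. Math. Soc.}, 34:909--936, 2021.

\bibitem{CCp} X. Chen and J. Cheng. The $L^\infty$ estimates for parabolic complex Monge--Amp\`ere and Hessian equations. arXiv:2201.13339.

\bibitem{CCX} Chen, Cheng and Xu. Preprint on the pseudo-Calabi flow, 2026. Cited here as described in \cite{TZ}, where it is reference [9].

\bibitem{CZ} X. Chen and K. Zheng. The pseudo-Calabi flow. {\em J. Reine Angew. Math.}, 674:195--251, 2013.

\bibitem{De} J.-P. Demailly. {\em Complex analytic and differential geometry}. Online book, 2012.

\bibitem{FGP} T. Fei, B. Guo and D. H. Phong. On convergence criteria for the coupled flow of Li--Yuan--Zhang. {\em Math. Z.}, 292, 2019. arXiv:1808.06968.

\bibitem{GM} M. Gromov and V. Milman. A topological application of the isoperimetric inequality. {\em Amer. J. Math.}, 105:843--854, 1983.

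\bibitem{Hu} Q. Huang. Harnack inequality for the linearized parabolic Monge--Amp\`ere equation. {\em Trans. Amer. Math. Soc.}, 351:2025--2054, 1999.

\bibitem{LL} C. Li and Y. Li. Long-time existence of some geometric flows with bounded scalar curvature. arXiv:2606.10354.

\bibitem{LWZ} H. Li, B. Wang and K. Zheng. Global $C^{2,\alpha}$ estimate for complex Monge--Amp\`ere equations on compact K\"ahler manifolds. arXiv:2610.14870.

\bibitem{LiYau} P. Li and S.-T. Yau. On the parabolic kernel of the Schr\"odinger operator. {\em Acta Math.}, 156:153--201, 1986.

\bibitem{LY} Y. Li and Y. Yuan. Local curvature estimates along the $\kappa$-LYZ flow. arXiv:2009.12764.

\bibitem{LYZ} Y. Li, Y. Yuan and Y. Zhang. On a new geometric flow over K\"ahler manifolds. {\em Comm. Anal. Geom.}, 28, 2020.

\bibitem{Mo} J. Moser. A Harnack inequality for parabolic differential equations. {\em Comm. Pure Appl. Math.}, 17:101--134, 1964.

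\bibitem{OT} T. Ohsawa and K. Takegoshi. On the extension of $L^2$ holomorphic functions. {\em Math. Z.}, 195:197--204, 1987.

\bibitem{SC} L. Saloff-Coste. {\em Aspects of Sobolev-type inequalities}. Cambridge University Press, 2002.

\bibitem{TZ} J. Tian and K. Zheng. Moduli of continuity for the linearized complex Monge--Amp\`ere equation on compact K\"ahler manifolds. arXiv:2612.44063.

\bibitem{To} T. D. T\^o. Regularizing properties of complex Monge--Amp\`ere flows. arXiv:1604.06261.

\bibitem{Yau} S.-T. Yau. On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I. {\em Comm. Pure Appl. Math.}, 31:339--411, 1978.

\end{thebibliography}

\end{document}
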